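\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cstar}{\ensuremath{\mathrm{C}^*}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Cartan subalgebras and uniform property $\Gamma$]{A note on Cartan subalgebras with and without uniform property $\Gamma$}
\author{Claude}
\date{Autonomous unpublished manuscript}

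\begin{abstract}
We show that a classifiable \cstar-algebra can contain two \cstar-diagonals only one of which has relative uniform property $\Gamma$, solving Problem XLIX of Schafhauser, Tikuisis, and White. We also show that, in infinite-dimensional simple nuclear \cstar-algebras, this property is equivalent to the small boundary property for \cstar-diagonals, but not for general Cartan subalgebras.
\end{abstract}

\maketitle

\section{Introduction}

This note concerns Cartan subalgebras of simple nuclear \cstar-algebras. We are interested in whether the regularity of such a subalgebra, or equivalently of its groupoid, is determined by the \cstar-algebra which contains it.

Connes and Jones found a $\mathrm{II}_1$ factor with two Cartan subalgebras only one of which contains nontrivial central sequences (\cite{CJ82}). By the Connes--Feldman--Weiss theorem, this cannot happen in an amenable factor (\cite{CFW81}). Cartan subalgebras of nuclear \cstar-algebras are less rigid: every classifiable \cstar-algebra has one (\cite{Li20,ES26}), and they are typically far from unique (see \cite{LR19,MS22,KW25}). Schafhauser, Tikuisis, and White asked whether a unital simple separable nuclear \cstar-algebra can contain Cartan subalgebras both with and without relative uniform property $\Gamma$ (\cite[Problem XLIX]{STW25}). Toms recently constructed a simple nuclear \cstar-algebra which fails uniform property $\Gamma$ altogether (\cite{Tom26}), but no subalgebra of such an algebra has the relative property. We answer the question affirmatively (see Theorem \ref{ThmMain}).

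Our main construction bears some resemblance to the work of Braga, \v{S}pakula, and Vignati on Cartan subalgebras of quasi-local algebras (\cite{BSV25}), which builds on Ozawa's (\cite{Oza23}). They apply concentration of measure on spheres of rapidly growing dimension to obtain matrix algebras which are \emph{flat}, that is, spread evenly over the diagonal. These matrix algebras belong to the \cstar-algebra, but the geometry behind the diagonal cannot account for them. We use flat matrix algebras to give a \cstar-algebra a regularity property which its diagonal does not share. Since we have to deal with arbitrary continuous functions instead of Lipschitz ones, our main construction uses a topological counterpart of concentration of measure, a Borsuk--Ulam theorem.

We now give the definitions. All \cstar-algebras below are unital and separable, and subalgebras contain the unit. A maximal abelian subalgebra $D\subseteq A$ is a \emph{Cartan subalgebra} if its normalizers generate $A$ and there is a faithful conditional expectation $\Phi\colon A\to D$. It is a \emph{\cstar-diagonal} if, in addition, its pure states extend uniquely to states of $A$. By \cite{Kum86,Ren08}, Cartan subalgebras are precisely the inclusions $C(X)\subseteq \mathrm C^*_r(R,\Sigma)$, where $R$ is a topologically principal, second countable, locally compact Hausdorff \'etale groupoid with compact unit space $X$, and $\Sigma$ is a twist. Among these, \cstar-diagonals correspond to principal groupoids.

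Suppose that the set $T(A)$ of tracial states is nonempty, and write $\|a\|_{2,\tau}=\tau(a^*a)^{1/2}$. An abelian subalgebra $D=C(X)$ of $A$ has \emph{relative uniform property $\Gamma$} if for all $k\in\N$, all finite $\cF\subseteq A$, and all $\eps>0$ there are positive $p_1,\ldots,p_k\in D$ with sum $1$ such that
\begin{equation}\label{EqGamma}
\tau(p_i-p_i^2)<\eps,\qquad \|[p_i,a]\|_{2,\tau}<\eps,\qquad \big|\tau(ap_i)-\tfrac1k\tau(a)\big|<\eps
\end{equation}
for all $i\leq k$, $a\in\cF$, and $\tau\in T(A)$.\footnote{In \cite{KLTV24} this is phrased in terms of projections in the uniform tracial ultrapower of $A$ which are represented by sequences in $D$. The two formulations are equivalent, as one sees by passing to representing sequences.} Each $\tau\in T(A)$ restricts to a probability measure $\mu_\tau$ on $X$. For a Cartan subalgebra, these are exactly the invariant measures of the groupoid. We say that $D$ has the \emph{small boundary property} if $X$ has a basis of open sets $U$ such that $\mu_\tau(\partial U)=0$ for all $\tau\in T(A)$ (see \cite{LW00,KS20}).

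For free actions of countably infinite amenable groups the two properties are equivalent: one implication is due to Kerr and Szab\'o (\cite{KS20}), and the other to Kopsacheilis, Liao, Tikuisis, and Vaccaro (\cite{KLTV24}). The discussion following \cite[Problem XLIX]{STW25} raises two further questions. Does this equivalence extend to all Cartan subalgebras? And can the small boundary property of a general twisted groupoid be read off from its simple nuclear \cstar-algebra, as conjectured in the case of group actions? The following result, proved in Section \ref{SecMain}, solves the problem and answers the second question negatively.

\begin{theorem}\label{ThmMain}
There is a simple AH algebra $A$ with $A\cong A\otimes \M_{2^\infty}$ which contains \cstar-diagonals $D$ and $D'$ such that
\begin{enumerate}
\item $D'$ has relative uniform property $\Gamma$ and the small boundary property,
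\item $D$ has neither of these properties.
\end{enumerate}
Both diagonals arise from minimal, principal, amenable, untwisted \'etale groupoids.
\end{theorem}

As $A$ absorbs the CAR algebra, it is $\cZ$-stable, and hence classifiable. Nevertheless, every self-adjoint element of $D$ is constant on a set of measure at least $9/10$ for some invariant probability measure (see Theorem \ref{ThmAtoms}).

The answer to the first question depends on whether isotropy is allowed. The next two results are proved in Sections \ref{SecSBP} and \ref{SecIsotropy}, respectively.

\begin{theorem}\label{ThmSBP}
Let $A$ be a nuclear \cstar-algebra with a tracial state and with no finite-dimensional representations. A \cstar-diagonal of $A$ has relative uniform property $\Gamma$ if and only if it has the small boundary property.
\end{theorem}

\begin{theorem}\label{ThmAF}
There is a minimal topologically free action of a countable locally finite group $G$ on the Cantor set $X$ such that the Cartan subalgebra $C(X)$ of the simple AF algebra $C(X)\rtimes G$ does not have relative uniform property $\Gamma$.
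\end{theorem}

The small boundary property is automatic when $X$ is totally disconnected. So Theorem \ref{ThmSBP} fails for general Cartan subalgebras, while it shows that the usual diagonal of the AF algebra in Theorem \ref{ThmAF} has relative uniform property $\Gamma$. This gives a second, elementary, solution to Problem XLIX. It relies on traces which do not factor through $\Phi$, and on testing \eqref{EqGamma} against an element outside $C(X)$. In Theorem \ref{ThmMain} there are no such traces, and \eqref{EqGamma} fails already for $\cF=\{1\}$.

Our examples say nothing about the conjecture for free minimal actions of amenable groups. We also do not know whether their features can be combined.

\begin{problem}
Can a \cstar-diagonal of a simple AF algebra fail the small boundary property?
\end{problem}

Several ingredients of our constructions have earlier sources. The diagonal $D'$ is obtained from $D$ by tensoring, as in \cite{CJ82}, where central matrix algebras also come from nonabelian groups. Euler classes were brought to inductive limits by Villadsen (\cite{Vil98}), point evaluations of small weight are as in Goodearl's algebras (\cite{Goo92}), and our groupoid is an instance of the limits in \cite{BL20,Li20}. Borsuk--Ulam arguments were used to obstruct the marker property of nonminimal dynamical systems in \cite{TTY22,Shi23}.

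\section{Finite 2-groups and \texorpdfstring{\cstar}{C*}-diagonals}\label{SecMain}

Concentration of measure implies that a $1$-Lipschitz function on a sphere of large dimension is almost constant on some orbit of any given small group of isometries. We need a space on which every continuous function is constant on some orbit of a product of nonabelian $2$-groups. Borsuk--Ulam theorems for a single $p$-group follow from the Segal conjecture (see \cite{Bar92}). We need a version which allows the factors to be added one at a time, so we start by recalling the statement.

Let $G$ be a finite group, $Y$ a finite $G$-CW complex, and $U$ a finite-dimensional real representation of $G$. Write $S^U$ for the one-point compactification of $U$, based at $\infty$, and $Y_+$ for $Y$ with a disjoint base point. The equivariant stable cohomotopy of $Y$ in degree $U$ is the abelian group
\[
\pi_G^U(Y)=\varinjlim_W\,[Y_+\wedge S^W,S^{U\oplus W}]^G,
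\]
where $W$ runs over the multiples of the regular representation and the brackets denote based equivariant homotopy classes. Its $2$-adic completion is
\[
\widehat\pi_G^U(Y)=\varprojlim_k\,\pi_G^U(Y)/2^k\pi_G^U(Y).
\]
The next theorem is due to Carlsson (\cite{Car84}); see \cite{AHJM88} for the version graded by representations. We only use injectivity.

\begin{theorem}[Segal conjecture]\label{ThmSegal}
Let $G$ be a finite $2$-group, let $Y$ and $U$ be as above, and let $Z_1\subseteq Z_2\subseteq\cdots$ be finite free $G$-CW complexes with contractible union. Then the projections $Y\times Z_N\to Y$ induce an isomorphism
\[
\widehat\pi_G^U(Y)\longrightarrow\varprojlim_N\widehat\pi_G^U(Y\times Z_N).
\]
\end{theorem}

The \emph{Euler class} of $(Y,U)$ is the element of $\widehat\pi_G^U(Y)$ given by the map $Y_+\to S^U$ which sends $Y$ to $0$. We call $(Y,U)$ \emph{essential} if this class is nonzero. In that case, every continuous equivariant map $s\colon Y\to U$ has a zero, since otherwise $ts$, for $t\in[0,\infty]$, would be an equivariant nullhomotopy.

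\begin{lemma}\label{LemmaStep}
Let $G$ and $P$ be finite $2$-groups, $Y$ a finite $G$-CW complex, and $U$ a representation of $G\times P$. Let $U^P$ be its subspace of $P$-fixed vectors. If $(Y,U^P)$ is essential for $G$, then there is a finite free $P$-CW complex $E$ such that $(Y\times E,U)$ is essential for $G\times P$.
\end{lemma}

\begin{proof}
Let $P$ act trivially on $Y$. Restricting equivariant maps to $P$-fixed points defines a homomorphism
\[
\pi_{G\times P}^U(Y)\longrightarrow \pi_G^{U^P}(Y).
\]
The induced map on completions sends the Euler class to the Euler class. Hence $(Y,U)$ is essential for $G\times P$.

Let $(E'_N)_N$ and $(E_N)_N$ be the skeleta of contractible free complexes for $G$ and $P$, respectively, with finitely many cells in each dimension. By Theorem \ref{ThmSegal}, there is $N$ such that $(Y\times E'_N\times E_N,U)$ is essential. The Euler class of this pair is pulled back from that of $(Y\times E_N,U)$, so $E=E_N$ works.
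\end{proof}

The next lemma provides the flat matrix algebras. For a finite group $P$, consider the left $P$-set
\[
\Lambda(P)=P\sqcup P/[P,P].
\]
An operator on $\ell_2(\Lambda(P))$ which commutes with $P$ has constant diagonal along each of the two orbits.

\begin{lemma}\label{LemmaFlat}
If $P$ is a finite $2$-group, there is a unital $*$-homomorphism $\theta\colon \M_2\to\cB(\ell_2(\Lambda(P)))$ whose range commutes with $P$.
\end{lemma}

\begin{proof}
Each one-dimensional representation of $P$ occurs once in $\ell_2(P)$ and once in $\ell_2(P/[P,P])$. Every other irreducible representation occurs only in $\ell_2(P)$, with multiplicity equal to its dimension. This dimension divides $|P|$, so it is even. The commutant of $P$ is therefore a direct sum of matrix algebras of even size.
\end{proof}

Note that the second orbit can be made negligible: if $P$ is the $m$-th power of the quaternion group, then $|P|=8^m$ and $|P/[P,P]|=4^m$. We are ready for the main construction.

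\begin{theorem}\label{ThmAtoms}
Let $0<\eps<1$. There is a principal amenable \'etale groupoid $R$ with compact metrizable unit space $X$ such that $A=\mathrm C^*_r(R)$ has the following properties.
\begin{enumerate}
\item $A$ is a simple AH algebra and $A\cong A\otimes \M_{2^\infty}$.
\item For every continuous $f\colon X\to\R$ there are $\tau\in T(A)$ and $t\in\R$ such that $\mu_\tau(f^{-1}(\{t\}))\geq 1-\eps$.
\end{enumerate}
\end{theorem}

\begin{proof}
We recursively choose finite $2$-groups $P_n$, finite free $P_n$-CW complexes $E_n$, and finite sets $J_n$. We put
\[
G_n=P_1\times\cdots\times P_n,\qquad Y_n=E_1\times\cdots\times E_n,\qquad \Omega_n=J_1\times\cdots\times J_n,
\]
and we shall also define an action of $G_n$ on $\Omega_n$. For $n=0$ all three objects are singletons. Let
\[
A_n=\{a\in C(Y_n,\cB(\ell_2(\Omega_n)))\mid a(gy)=ga(y)g^{-1}\text{ for all }g\in G_n,\ y\in Y_n\}.
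\]
As $G_n$ acts freely on $Y_n$, this is the endomorphism algebra of a vector bundle over the finite complex $Y_n/G_n$, and its irreducible representations are point evaluations. Let $U_n$ be the representation of $G_n$ on the real functions on $G_n$ with sum zero. We shall ensure that $(Y_n,U_n)$ is essential. This holds for $n=0$, where the Euler class is the $2$-adic integer $1$.

Fix a dense sequence in each $A_m$ as soon as this algebra is defined, and suppose that the construction, including the connecting maps, has been carried out up to $n-1$. We make three choices, in this order.
\begin{enumerate}
\item[(a)] Choose a nonempty finite set $S_n\subseteq Y_{n-1}$ such that $\max_{s\in S_n}\|a(s)\|=\|a\|$ whenever $a\in A_{n-1}$ is the image of one of the first $n$ terms of the sequence in some $A_m$ with $m<n$.
\item[(b)] Choose a power $P_n$ of the quaternion group so large that the set $J_n=\Lambda(P_n)\sqcup(S_n\times\{0,1\})$ satisfies $|P_n|\geq(1-2^{-n}\eps)|J_n|$.
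\item[(c)] As $U_n^{P_n}\cong U_{n-1}$, use Lemma \ref{LemmaStep} to choose $E_n$ such that $(Y_n,U_n)$ is essential.
\end{enumerate}
Let $(g,h)\in G_{n-1}\times P_n$ act on $\Omega_n=\Omega_{n-1}\times J_n$ by
\[
(g,h)(\omega,j)=\begin{cases}(g\omega,hj)&\text{if }j\in\Lambda(P_n),\\ (\omega,j)&\text{if }j\in S_n\times\{0,1\}.\end{cases}
\]
For $y\in Y_{n-1}$, put $y^j=y$ if $j\in\Lambda(P_n)$ and $y^j=s$ if $j=(s,i)$. Then
\[
\psi_n(a)(y,e)=\bigoplus_{j\in J_n}a(y^j)
\]
defines a unital injective $*$-homomorphism $\psi_n\colon A_{n-1}\to A_n$. This completes the recursion. Let $A$ be the inductive limit, which is an AH algebra, and regard each $A_n$ as a subalgebra of $A$.

\begin{claim}
$A$ is simple and $A\cong A\otimes\M_{2^\infty}$.
\end{claim}

\begin{proof}
If $a$ is as in (a), then every point evaluation of $\psi_n(a)$ has norm $\|a\|$. Hence every nonzero quotient map on $A$ preserves the norm of $a$. Such elements are dense in $A$, so $A$ is simple.

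Let $\theta$ be given by Lemma \ref{LemmaFlat} for $P_n$. The constant functions
\[
1_{\ell_2(\Omega_{n-1})}\otimes\big(\theta(b)\oplus(1_{\ell_2(S_n)}\otimes b)\big),\qquad b\in\M_2,
\]
commute with $G_n$ and with the range of $\psi_n$. So they form a unital copy $N_n$ of $\M_2$ in $A_n\cap A_{n-1}'$. If $B_n$ is the commutant of $N_1\cup\cdots\cup N_n$ in $A_n$, then
\[
A_n=B_n\otimes N_1\otimes\cdots\otimes N_n\quad\text{and}\quad B_{n-1}\subseteq B_n.
\]
Therefore $A\cong B\otimes\M_{2^\infty}$ for $B=\varinjlim B_n$, and the claim follows.
\end{proof}

Let $X_n=(Y_n\times\Omega_n)/G_n$, and write $[y,\omega]$ for the class of $(y,\omega)$. The functions in $A_n$ whose values are diagonal matrices form a copy of $C(X_n)$. On these subalgebras, $\psi_n$ is induced by the continuous surjection
\[
q_n\colon X_n\to X_{n-1},\qquad q_n[(y,e),(\omega,j)]=[y^j,\omega].
\]
Put $X=\varprojlim X_n$, so that $C(X)\subseteq A$.

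\begin{claim}
There is a principal amenable \'etale groupoid $R$ on $X$ such that this inclusion is isomorphic to $C(X)\subseteq \mathrm C^*_r(R)$.
\end{claim}

\begin{proof}
For $m\leq n$, the relation on $\Omega_n$ of agreeing in the coordinates $m+1,\ldots,n$ is $G_n$-invariant, by induction on $n$. Let $R_{m,n}$ consist of the pairs $([y,\omega],[y,\omega'])$ in which $\omega$ and $\omega'$ are so related. Then $R_{n,n}$ is the equivalence relation given by the fibers of the covering map $X_n\to Y_n/G_n$, and $R_{m,n}$ is a clopen subrelation. Taking matrix entries identifies $A_n$ with the convolution algebra $C(R_{n,n})$. For $m<n$, the map $q_n$ sends each class of $R_{m,n}$ bijectively onto a class of $R_{m,n-1}$. The map $\psi_n$ pulls a function back from $R_{n-1,n-1}$ to $R_{n-1,n}$ and extends it by zero.

It follows that $R_m=\varprojlim_n R_{m,n}\cong R_{m,m}\times_{X_m}X$ is a compact \'etale equivalence relation on $X$. It is open in $R_{m+1}$, being the preimage of $R_{m,m+1}$. So $R=\bigcup_mR_m$, with the inductive limit topology, is a principal \'etale groupoid. It is amenable because it is an increasing union of compact open subgroupoids. Pulling back from $R_{n,n}$ to $R_n$ gives embeddings $A_n\to \mathrm C^*_r(R)$ which are compatible with the connecting maps. Every function in $C(R_m)$ is a uniform limit of functions pulled back from the relations $R_{m,n}$, and on $C(R_m)$ the \cstar-norm is at most $|\Omega_m|$ times the uniform norm. Thus the resulting embedding of $A$ is surjective.
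\end{proof}

We are left with (2). Let $Y=\prod_nE_n$, with its action of $G=\bigcup_nG_n$, and write $y_{\leq n}$ for the image of $y\in Y$ in $Y_n$.

\begin{claim}\label{ClaimConstant}
Every continuous $F\colon Y\to\R$ is constant on some $G$-orbit.
\end{claim}

\begin{proof}
Fix $n$ and a point $z\in\prod_{m>n}E_m$. Send $y\in Y_n$ to the orthogonal projection onto $U_n$ of the function $g\mapsto F(g^{-1}y,z)$. This map is continuous and equivariant, so it has a zero by (c). Hence the closed sets
\[
\{y\in Y\mid F\text{ is constant on }G_ny\}
\]
are nonempty. They decrease with $n$, so they have a common point.
\end{proof}

The subset $P_1\times\cdots\times P_n$ of $\Omega_n$ is a copy of $G_n$ with the action by left translation, and (b) gives $|G_n|\geq(1-\eps)|\Omega_n|$. The formula $\iota(y)=([y_{\leq n},1])_n$ defines a continuous map $\iota\colon Y\to X$. Given $f$, Claim \ref{ClaimConstant} provides $y\in Y$ and $t\in\R$ such that $f=t$ on $\iota[Gy]$.

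For each $n$, let $\tau_n$ be a state on $A$ whose value at $a\in A_n$ is the normalized trace of $a(y_{\leq n})$. Any weak$^*$ cluster point $\tau$ of $(\tau_n)_n$ is tracial. As $[y_{\leq n},g]=[g^{-1}y_{\leq n},1]$ for $g\in G_n$, every positive $h\in C(X_n)$ satisfies
\[
\tau_n(h)\geq\frac1{|\Omega_n|}\sum_{g\in G_n}h(\iota(g^{-1}y))\geq(1-\eps)\inf_{x\in\iota[Gy]}h(x).
\]
The same lower bound then holds for $\tau(h)$ and, by density, for all positive $h\in C(X)$. Taking $h=\max\{0,1-N|f-t|\}$ and letting $N\to\infty$, we obtain $\mu_\tau(f^{-1}(\{t\}))\geq1-\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Let $A$ and $D=C(X)$ be given by Theorem \ref{ThmAtoms} for $\eps=1/10$. As $R$ is principal, $D$ is a \cstar-diagonal, and as $A$ is simple, $R$ is minimal.

Suppose that $p\in D$ is a positive contraction with $|\tau(p)-1/2|<1/10$ for all $\tau\in T(A)$. Choose $\tau$ and $t$ such that $p=t$ on a set of $\mu_\tau$-measure at least $9/10$. Then $|\tau(p)-t|\leq1/10$, so $3/10\leq t\leq7/10$, and
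\[
\tau(p-p^2)\geq\tfrac9{10}\,t(1-t)>\tfrac1{10}.
\]
Thus \eqref{EqGamma} cannot be satisfied for $k=2$, $\cF=\{1\}$, and $\eps=1/10$.

Let $D_{2^\infty}$ be the usual diagonal of $\M_{2^\infty}$. Then $D\otimes D_{2^\infty}$ is the \cstar-diagonal of $A\otimes\M_{2^\infty}$ given by the product of $R$ with the tail equivalence relation on $\{0,1\}^\N$. This groupoid is again minimal, principal, and amenable. Every tracial state on $A\otimes\M_{2^\infty}$ is a product trace. Hence \eqref{EqGamma} is satisfied by projections $p_1,\ldots,p_k\in1\otimes D_{2^\infty}$ with sum $1$ which have traces close to $1/k$ and lie in sufficiently late tensor factors. Let $D'$ be the image of $D\otimes D_{2^\infty}$ under an isomorphism $A\otimes\M_{2^\infty}\to A$.

The assertions about the small boundary property follow from Theorem \ref{ThmSBP}, whose proof is independent of this section.
\end{proof}

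\begin{remark}
It is important that the groups $P_n$ are nonabelian. If $P$ is abelian, each character occurs exactly once in $\ell_2(P)$, so making all multiplicities even would require at least $|P|$ additional points. The free orbit $G_n$ would then occupy a vanishing proportion of $\Omega_n$. This is why we use Theorem \ref{ThmSegal} instead of the classical Borsuk--Ulam theorem.
\end{remark}

\section{Flat kernels and the small boundary property}\label{SecSBP}

The proof in \cite{KS20} that the small boundary property implies relative uniform property $\Gamma$ uses tilings of the acting group. We use a random construction instead, and then remove the randomness for all invariant measures at once.

Let $A$ and $D=C(X)$ be as in Theorem \ref{ThmSBP}, fix a metric $d$ on $X$, and write $A=\mathrm C^*_r(R,\Sigma)$. As $R$ is principal, we regard it as an equivalence relation on $X$ with its own topology, and all sums below run over an equivalence class. The classes are infinite, since a finite one would give a finite-dimensional representation. Every $\tau\in T(A)$ satisfies $\tau=\tau\circ\Phi$, and invariance of $\mu_\tau$ means that
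\begin{equation}\label{EqInv}
\int\sum_yb(x,y)\,d\mu_\tau(x)=\int\sum_xb(x,y)\,d\mu_\tau(y)
\end{equation}
for all bounded Borel functions $b$ on $R$ with compact support. For $a\in C_c(R,\Sigma)$ and $p\in C(X,\R)$, we have
\begin{equation}\label{EqComm}
\|[p,a]\|_{2,\tau}^2=\int\sum_y|a(x,y)|^2(p(x)-p(y))^2\,d\mu_\tau(x).
\end{equation}
A kernel $b\in C_c(R,\R)$ acts on functions on $X$ by $(b*F)(x)=\sum_yb(x,y)F(y)$. For compact $K\subseteq R$, we put $K_x=\{y\mid(x,y)\in K\}$. These sets are finite, with uniformly bounded cardinality.

\begin{lemma}\label{LemmaKernel}
For every $\delta>0$ there is a symmetric $w\in C_c(R,\R)$ such that $0\leq w\leq\delta$ and $w*1=1$.
\end{lemma}

\begin{proof}
Fix an integer $N>1/\delta$. As $X$ is compact and the classes are infinite, there is a symmetric nonnegative $b\in C_c(R,\R)$ such that each $b(x,\cdot)$ is nonzero at $N$ or more points. After rescaling, assume $b*1\leq1/2$. Let $v$ be obtained from $b$ by adding $1-b*1$ on the diagonal. Then $v$ is symmetric and nonnegative, $v*1=1$, and $v$ acts as a positive contraction on $\ell_2$ of each class. So its convolution powers $v^n$ decrease to the projection onto its fixed vectors.

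A fixed vector $\zeta$ satisfies $\sum_{x,y}b(x,y)|\zeta(x)-\zeta(y)|^2=0$, and hence $|\zeta(x)|^2\leq\|\zeta\|^2/N$ for all $x$. Thus the continuous functions $x\mapsto v^n(x,x)$ decrease to a limit which is at most $1/N$. By compactness, there is $n$ such that $v^n(x,x)<\delta$ for all $x$. Since $v^n$ is a positive operator, all its entries are less than $\delta$, and we take $w=v^n$.
\end{proof}

For a bounded Borel function $F\colon X\to\R$, put $\|F\|_1=\sup_\tau\int|F|\,d\mu_\tau$. Let $\cJ$ be the set of bounded Borel functions which are $\|\cdot\|_1$-limits of continuous ones. The approximants can be truncated, so any locally Lipschitz function of finitely many elements of $\cJ$ is in $\cJ$. By \eqref{EqInv}, $\cJ$ is also invariant under all kernels in $C_c(R,\R)$.

If $U\subseteq X$ is Borel and $\mu_\tau(\partial U)=0$ for all $\tau$, then $\chi_U\in\cJ$. Indeed, the continuous functions $\chi_U\min\{1,n\,d(\cdot,\partial U)\}$ converge to $\chi_U$ in $\|\cdot\|_1$, by Dini's theorem on $T(A)$. So, under the small boundary property, $X$ has finite partitions into sets of arbitrarily small diameter whose indicators are in $\cJ$. In particular, the finitely valued elements of $\cJ$ are then dense in $\cJ$.

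By a \emph{local rule} we mean a map $g\mapsto c[g]$ on the set of real functions on $X$ which preserves $\cJ$, and for which there are $C>0$ and a compact $K\subseteq R$ such that
\begin{equation}\label{EqLocal}
|c[g](x)-c[g'](x)|\leq C\sum_{y\in K_x}|g(y)-g'(y)|
\end{equation}
for all $g$, $g'$, and $x$. We write $\mathbb E\,c[g](x)$ for the expectation when the values $g(y)$ are independent standard Gaussian variables. The next lemma is an instance of the method of conditional expectations (\cite{ES73}).

\begin{lemma}\label{LemmaDerandom}
Suppose that $D$ has the small boundary property. Let $\eta>0$ and let $c$ be a local rule with $\mathbb E\,c[g](x)\leq\eta$ for all $x\in X$. Then there is $g\in C(X,\R)$ such that $\int c[g]\,d\mu_\tau<4\eta$ for all $\tau\in T(A)$.
\end{lemma}

\begin{proof}
By \eqref{EqLocal}, we may replace the Gaussian law by a probability measure $\nu$ on a finite set $L\subseteq\R$ while keeping all expectations at most $2\eta$. Pick $\kappa\in C_c(R,\R)$ with $\kappa=1$ on $K$, and let $K'$ be its support. The set $(K')^{-1}K'\setminus X$ is compact and consists of pairs of distinct points. Hence there is $r>0$ such that distinct points of any $K'_x$ are at distance at least $r$. Partition $X$ into sets $V_1,\ldots,V_M$ of diameter less than $r$ whose indicators are in $\cJ$. Each $K'_x$ meets each $V_j$ at most once.

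We recursively choose $L$-valued functions $\ell_1,\ldots,\ell_M\in\cJ$. Given the first $j$ of them, put
\[
c_j=\int_{L^{M-j}} c\Big[\sum_{i\leq j}\ell_i\chi_{V_i}+\sum_{i>j}\lambda_i\chi_{V_i}\Big]\,d\nu^{M-j}(\lambda)\in\cJ.
\]
As the points of $K_x$ lie in different sets $V_i$, we have $c_0\leq2\eta$.

Suppose that $\ell_1,\ldots,\ell_{j-1}$ have been chosen. For $\lambda\in L$, let $F_\lambda$ be the function $c_j-c_{j-1}$ which results from the constant choice $\ell_j=\lambda$. Then $\sum_\lambda\nu(\lambda)F_\lambda=0$ and, for an arbitrary choice of $\ell_j$,
\[
c_j(x)-c_{j-1}(x)=\sum_{y\in V_j}\kappa(x,y)F_{\ell_j(y)}(x).
\]
Indeed, both sides vanish if $K_x\cap V_j=\emptyset$, and both equal $F_{\ell_j(y)}(x)$ if $K_x\cap V_j=\{y\}$. Define $H_\lambda\in\cJ$ by $H_\lambda(y)=\sum_x\kappa(x,y)F_\lambda(x)$. By \eqref{EqInv},
\[
\int(c_j-c_{j-1})\,d\mu_\tau=\int_{V_j}H_{\ell_j(y)}(y)\,d\mu_\tau(y).
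\]
Choose finitely valued $H'_\lambda\in\cJ$ with $\sum_\lambda\|H_\lambda-H'_\lambda\|_1\leq\eta/(2M)$, and let $\ell_j(y)$ be the least $\lambda$ which minimizes $H'_\lambda(y)$. Then $\ell_j\in\cJ$, since it is a function of finitely many finitely valued elements of $\cJ$. As $\sum_\lambda\nu(\lambda)H_\lambda=0$, we have $\min_\lambda H_\lambda\leq0$, and therefore
\[
H_{\ell_j(y)}(y)\leq2\sum_\lambda|H_\lambda(y)-H'_\lambda(y)|.
\]
Thus $\int(c_j-c_{j-1})\,d\mu_\tau\leq\eta/M$ for all $\tau$.

After $M$ steps, $g'=\sum_j\ell_j\chi_{V_j}\in\cJ$ satisfies $\int c[g']\,d\mu_\tau\leq3\eta$ for all $\tau$. By \eqref{EqLocal} and \eqref{EqInv}, the map $c$ is Lipschitz for $\|\cdot\|_1$. So any continuous $g$ close enough to $g'$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmSBP}]
Suppose that $D$ has the small boundary property, and fix $k$, $\cF$, and $0<\eps<1$. By linearity and density, we may assume that $\cF$ consists of self-adjoint contractions in $C_c(R,\Sigma)$. Define $\delta$ by $4k(1+2|\cF|)\delta=\eps^2$. By smoothing the indicators of $k$ intervals of equal Gaussian measure, choose Lipschitz functions $\varphi_1,\ldots,\varphi_k\colon\R\to[0,1]$ with sum $1$ such that a standard Gaussian variable $Z$ satisfies
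\[
\mathbb E\,\varphi_i(Z)=1/k\quad\text{and}\quad\mathbb E\,(\varphi_i(Z)-\varphi_i(Z)^2)\leq\delta.
\]

Since $A$ is nuclear, $R$ is amenable (\cite{Tak14}). So there is $\xi\in C_c(R,\R)$ such that each $\xi(x,\cdot)$ is a unit vector in $\ell_2$, and $\|\xi(x,\cdot)-\xi(y,\cdot)\|$ is as small as we wish for all $(x,y)$ in the supports of the elements of $\cF$. In the spirit of \cite{CW80}, for $g\colon X\to\R$ we put
\[
p_i=\varphi_i\circ(\xi*g).
\]
When $g$ is Gaussian, $(\xi*g)(x)$ is a standard Gaussian variable, and the variance of $(\xi*g)(x)-(\xi*g)(y)$ is $\|\xi(x,\cdot)-\xi(y,\cdot)\|^2$. We can therefore fix $\xi$ so that, for all $a\in\cF$, $i\leq k$, and $x\in X$, both
\begin{equation}\label{EqCostOne}
p_i(x)-p_i(x)^2\qquad\text{and}\qquad\sum_y|a(x,y)|^2(p_i(x)-p_i(y))^2
\end{equation}
have expectation at most $\delta$.

As $\xi$ has compact support, there is $N$ such that each $p_i(y)$ is independent of $p_i(y')$ for all but at most $N$ points $y'$. Averages of these variables against a flat vector are thus concentrated. To be precise, let $w$ be given by Lemma \ref{LemmaKernel} for $\delta/N$. Expanding the square, we see that
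\begin{equation}\label{EqCostTwo}
\Big(\sum_yw(x,y)\,\Phi(a)(y)\big(p_i(y)-\tfrac1k\big)\Big)^2
\end{equation}
has expectation at most $N\max w\leq\delta$.

Let $c[g](x)$ be the sum of the $k(1+2|\cF|)$ nonnegative quantities in \eqref{EqCostOne} and \eqref{EqCostTwo}. This is a local rule, since the $p_i$ are bounded and $c$ is built from kernels and locally Lipschitz operations. By Lemma \ref{LemmaDerandom}, there is $g\in C(X,\R)$ such that each of these quantities has integral less than $\eps^2$ for every $\mu_\tau$. The corresponding $p_i$ are positive elements of $D$ with sum $1$, and \eqref{EqComm} gives the first two conditions in \eqref{EqGamma}. As $w$ is symmetric and $w*1=1$, \eqref{EqInv} gives
\[
\tau(ap_i)-\tfrac1k\tau(a)=\int w*\big(\Phi(a)(p_i-\tfrac1k)\big)\,d\mu_\tau.
\]
The third condition now follows from the Cauchy--Schwarz inequality.

The converse does not use the groupoid and is essentially known (see \cite{KLTV24} and \cite{EN24}); we include a short argument. For $\eps>0$, let $O_\eps$ be the set of $f\in C(X,\R)$ such that $\sup_\tau\mu_\tau(\{|f|\leq s\})<\eps$ for some $s>0$. This set is open. To see that it is dense, fix $f\in C(X,\R)$, $\delta>0$, and $k>1/\eps$, and put $t_i=i\delta/k$. Let $\varphi\colon\R\to[0,1]$ be a Lipschitz function which equals $1$ near $0$ and is supported in $(-\delta/2k,\delta/2k)$, so that $\sum_i\varphi(f+t_i)\leq1$. Take $p_1,\ldots,p_k$ as in \eqref{EqGamma} for $\cF=\{\varphi(f+t_i)\mid i\leq k\}$ and a tolerance $\eta>0$. The function $f'=f+\sum_it_ip_i$ is within $\delta$ of $f$, and
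\[
\Big|\varphi(f')-\sum_i\varphi(f+t_i)p_i\Big|\leq\delta\operatorname{Lip}(\varphi)\sum_i(p_i-p_i^2).
\]
Hence $\tau(\varphi(f'))\leq1/k+k\eta(1+\delta\operatorname{Lip}(\varphi))$ for all $\tau$, and $f'\in O_\eps$ if $\eta$ is small. By the Baire category theorem, the functions $f$ whose zero set is null for every $\mu_\tau$ are dense in $C(X,\R)$. The corresponding sets $\{f>0\}$ form the required basis.
\end{proof}

\section{Cartan subalgebras with isotropy}\label{SecIsotropy}

In this section we show that Theorem \ref{ThmSBP} does not extend to Cartan subalgebras. As in Joseph's examples (\cite{Jos24}), our action is topologically free but has a fixed point set of positive measure. We arrange that traces can assign signs to the points of this set arbitrarily.

\begin{proof}[Proof of Theorem \ref{ThmAF}]
We recursively define finite sets $\Omega_n$ and finite-dimensional vector spaces $H_n$ over $\mathbb F_2$. Let $G_n$ be the wreath product $H_n\wr\mathrm{Sym}(\Omega_n)$, that is, the group of permutations of $\Omega_n\times H_n$ of the form
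\[
g(\omega,h)=(g\omega,\,h+c_n(g,\omega)).
\]
Thus $G_n$ acts transitively on $\Omega_n$, and $c_n\colon G_n\times\Omega_n\to H_n$ is a cocycle. Start with a singleton $\Omega_0$ and $H_0=\mathbb F_2$, and let $u$ be the nontrivial element of $G_0$.

Let $\Omega_{n+1}$ be the $G_n$-set consisting of $k_n\geq1$ copies of $\Omega_n$ and one free orbit, where $k_n$ is so large that
\begin{equation}\label{EqProportion}
k_n|\Omega_n|\geq(1-2^{-n-2})|\Omega_{n+1}|.
\end{equation}
Let $q_n\colon\Omega_{n+1}\to\Omega_n$ be an equivariant map which is the identity on each copy of $\Omega_n$. Let $H_{n+1}$ be a direct sum of copies of $H_n$, one for each $G_n$-orbit in $\Omega_{n+1}$. For $g\in G_n$ and $\omega\in\Omega_{n+1}$, define $c_{n+1}(g,\omega)$ to be $c_n(g,q_n\omega)$, placed in the summand indexed by the orbit of $\omega$. This is a cocycle, so it defines a homomorphism $G_n\to G_{n+1}$, which is injective because of the free orbit.

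The locally finite group $G=\bigcup_nG_n$ acts on the Cantor set $X=\varprojlim\Omega_n$. The action is minimal, as $G_n$ is transitive on $\Omega_n$. It is topologically free, as every point of $\Omega_n$ has a preimage in the free $G_n$-orbit. Hence $A=C(X)\rtimes G$ is simple (\cite{AS94}) and $C(X)$ is a Cartan subalgebra (\cite{Ren08}). The finite-dimensional algebras $C(\Omega_n)\rtimes G_n$ have dense union, so $A$ is AF. By transitivity, the uniform measures on the sets $\Omega_n$ are compatible, and they define an invariant probability measure $\mu$ on $X$.

Put $W_0=\Omega_0$, and let $W_{n+1}\subseteq\Omega_{n+1}$ be the union of the $k_n$ copies of $W_n$. By induction, $W_n$ is the fixed point set of $u$ in $\Omega_n$, and the vectors $c_n(u,\omega)$, for $\omega\in W_n$, are linearly independent. The fixed point set of $u$ in $X$ is $W=\varprojlim W_n$, and \eqref{EqProportion} gives $\mu(W)\geq1/2$. Write $v_g$ for the canonical unitaries of $A$.

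\begin{claim}\label{ClaimSigns}
For every $f\in C(X,\R)$, we have $\sup_{\tau\in T(A)}|\tau(v_uf)|\geq\int_W|f|\,d\mu$.
\end{claim}

\begin{proof}
Composing the natural map from $A$ to the von Neumann algebra of the orbit equivalence relation of $(X,\mu)$ with its canonical trace gives $\tau_0\in T(A)$ such that
\[
\tau_0(v_gh)=\int_{\{x\mid gx=x\}}h\,d\mu\qquad\text{for all }g\in G\text{ and }h\in C(X).
\]
By density, we may assume that $f\in C(\Omega_n,\R)$. By linear independence, there is a linear map $\chi_n\colon H_n\to\mathbb F_2$ such that
\[
(-1)^{\chi_n(c_n(u,\omega))}f(\omega)=|f(\omega)|\qquad\text{for all }\omega\in W_n.
\]
For $m\geq n$, let $\chi_{m+1}$ be the composition of $\chi_m$ with the map $H_{m+1}\to H_m$ which adds the coordinates. For $g\in G$ and $x=(x_m)_m\in X$, the sign $\sigma_g(x)=(-1)^{\chi_m(c_m(g,x_m))}$ is then the same for all $m\geq n$ with $g\in G_m$. So $\sigma$ is a continuous cocycle, and there is an automorphism $\alpha$ of $A$ which fixes $C(X)$ pointwise and sends $v_g$ to $v_g\sigma_g$. The tracial state $\tau=\tau_0\circ\alpha$ satisfies
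\[
\tau(v_uf)=\int_W\sigma_uf\,d\mu=\int_W|f|\,d\mu.\qedhere
\]
\end{proof}

Suppose that $p_1,p_2\in C(X)$ satisfy \eqref{EqGamma} for $k=2$, $\cF=\{v_u\}$, and some $\eps>0$. The function $f=p_1-1/2$ satisfies $|f|\geq2f^2=1/2-2(p_1-p_1^2)$. Claim \ref{ClaimSigns} then gives
\[
\eps\geq\int_W|f|\,d\mu\geq\tfrac14-2\eps.
\]
Hence $\eps\geq1/12$, and $C(X)$ does not have relative uniform property $\Gamma$.
\end{proof}

\end{document}
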